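\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newcommand{\F}{\mathbb F}
\newcommand{\Qlb}{\overline{\mathbb Q}_\ell}
\newcommand{\kk}{\mathrm k}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}\newcommand{\cI}{\mathcal I}\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}\newcommand{\cL}{\mathcal L}\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}\newcommand{\cP}{\mathcal P}\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\pH}{{}^p\!H}
\newcommand{\rH}{\mathrm H}
\newcommand{\Av}{\mathrm M}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\op}{op}
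\DeclareMathOperator{\tp}{top}\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\Sym}{Sym}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SL}{\mathrm{SL}}\newcommand{\SO}{\mathrm{SO}}
\newcommand{\St}{\mathrm{St}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Zeros of $L$-functions of cusp forms]{Equidistribution of Zeros of $L$-functions of Cusp Forms on $\PGL_n$ over Function Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11M50; Secondary 11F70, 14F20}

\begin{abstract}
We prove the Katz--Sarnak equidistribution law, in the limit of a large constant field, for the standard $L$-functions of all cuspidal representations of $\PGL_n$ over a function field with prescribed generic tame ramification. The genus or the number of ramified places is assumed to be large. The symmetry is orthogonal for $n=2$ and unitary for $n\ge3$. It follows that almost all of these $L$-functions vanish at the centre to the least order allowed by the functional equation.
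\end{abstract}

\maketitle

\section{Introduction}

\subsection{An overview}
Let $X$ be a smooth projective geometrically connected curve of genus $g$ over $\F_q$, and let $S\subset X(\F_q)$ be non-empty. Let $n\geq 2$ and $G=\PGL_n$. For $\nu\ge1$, put $Q=q^\nu$, and write $E_\nu$ for the function field of $X\otimes\F_Q$ and $\mathbb A_\nu$ for its ring of adeles.

The $L$-function of a cuspidal representation $\pi$ of $G(\mathbb A_\nu)$ is the characteristic polynomial of a unitary matrix $\Theta_\pi$. We determine the limiting distribution of $\Theta_\pi$ when $\pi$ runs over \emph{all} cuspidal representations with given ramification and $\nu\to\infty$.

The Katz--Sarnak philosophy predicts the Haar measure of a classical group; see \cite{KS2} and \cite{SST} for families of cusp forms. For families parametrized by the points of a variety, such laws follow from Deligne's equidistribution theorem and a computation of monodromy \cite{KS1}. A family of cusp forms comes with no such parameter space. For $\GL_1$ this difficulty was overcome by Katz \cite{Ka2}, and by Forey, Fres\'an and Kowalski \cite{FFK}. Their theory can be applied to the twists of one cusp form by characters, but on $\PGL_n$ only boundedly many twists remain in a family. In higher rank one knows the size of many families \cite{De3,Y}, the distribution of Hecke eigenvalues \cite{SaT}, and, over number fields, the density of low-lying zeros for test functions of restricted support \cite{ILS,ShT}. To our knowledge the full law was open, already for $\PGL_2$.

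For each $s\in S$, choose characters $\chi_{s,1},\dots,\chi_{s,n}$ of $\F_q^\times$ with trivial product. We work under the following hypotheses.

\smallskip
The assumption $\star$:
\begin{itemize}
\item[(a)] For each $s$, the characters $\chi_{s,i}$ are non-trivial and pairwise distinct.
\item[(b)] If $0<k<n$ and $J_s\subset\{1,\dots,n\}$ has $k$ elements for each $s$, then $\prod_{s\in S}\prod_{i\in J_s}\chi_{s,i}\ne1$.
\item[(c)] Either $g\ge19$, or $|S|\ge 6n+19$.
\end{itemize}

\begin{defn}
Let $\cF_\nu$ be the set of cuspidal automorphic representations $\pi$ of $G(\mathbb A_\nu)$ which are unramified outside $S$, and whose component at each $s\in S$ is a principal series $\mu_1\times\dots\times\mu_n$, with $\mu_i$ tame and inducing $\chi_{s,i}\circ\Nm_{\F_Q/\F_q}$ on the units.
\end{defn}

Put $N=n(2g-2+|S|)$. For $\pi\in\cF_\nu$ we have
$$L(z,\pi)=\det(1-Q^{1/2-z}\Theta_\pi)$$
for a conjugacy class $\Theta_\pi$ in $\mathrm U(N)$. The number $\delta_\nu=\det\Theta_\pi$ does not depend on $\pi$. (See Lemma \ref{spectral}.) We set
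$$\cG_\nu=\begin{cases}\{u\in \mathrm O(N):\det u=\delta_\nu\}&\text{if }n=2,\\ \{u\in \mathrm U(N):\det u=\delta_\nu\}&\text{if }n\ge3.\end{cases}$$
This is a coset of $\SO(N)$ or $\mathrm{SU}(N)$, and we give it the invariant probability measure.

\begin{thm}\label{main}
Assume $\star$. For every continuous class function $f$ on $\mathrm U(N)$,
$$\lim_{\nu\to\infty}\Big(\frac1{|\cF_\nu|}\sum_{\pi\in\cF_\nu}f(\Theta_\pi)-\int_{\cG_\nu}f\Big)=0 .$$
If $f$ is a character of $\mathrm U(N)$, the difference is $O(q^{-\nu/2})$.
\end{thm}

\begin{cor}\label{central}
Assume $\star$. For a proportion of the $\pi\in\cF_\nu$ that tends to $1$, the order of $L(z,\pi)$ at $z=1/2$ is $1$ if $n=2$ and $\delta_\nu=-1$, and is $0$ otherwise.
\end{cor}

\begin{rmk}
Data satisfying (a) and (b) exist for every $n$ and $|S|$ over suitable fields, so the theorem covers both $\F_q(t)$ with a large level and curves of large genus with one ramified place. (See Section \ref{examples}.) We do not treat the everywhere unramified family, or the limit of growing conductor with $Q$ fixed.
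\end{rmk}

\subsection{Structure of this paper}
One step of the proof resembles Shi's computation of periods of Deligne--Lusztig characters \cite{Sh}, which builds on \cite{R} and \cite{LMS}. There a multiplicity is placed in a sequence indexed by the powers of Frobenius. A dimension estimate shows that the sequence has a finite limit, to which only the largest strata contribute. A sequence of this kind with a finite limit is constant, so the limit is the multiplicity.

We apply this constancy principle to multiplicities of perverse sheaves. Up to a small error, each moment of $\Theta_\pi$ is the trace of $F^\nu$ on a space of morphisms between perverse sheaves (Theorem \ref{moment}). Whenever the limit of the moment can be found, it is the exact dimension of that space. Sections \ref{s-bundles} and \ref{s-low} find the limits up to order eight: by a dimension estimate, only the identity contributes to the trace formula. Section \ref{s-moment} constructs the sheaves. Section \ref{s-group} proves the following, which allows us to pass from order eight to all orders. (See Theorems \ref{tannaka} and \ref{big} for details.)

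\begin{thm}
The spaces of morphisms that compute the moments are the spaces of invariant tensors of a reductive group $H\subset\SL_N$. We have $H=\SO_N$ if $n=2$, and $H=\SL_N$ if $n\geq3$.
\end{thm}

Section \ref{s-proof} deduces Theorem \ref{main} and gives examples. The appendix collects what we need about weights.

Several other ideas are borrowed. The use of (b) to make every automorphic function cuspidal is Arinkin's; see \cite[\S3]{De3} and \cite{Y}. Exactness of Hecke functors is a theme of Gaitsgory \cite{Ga}, and perverse Hecke kernels were used by Sawin and Templier \cite{SaT}. Reading perversity and multiplicities from trace functions follows Katz \cite{Ka1}. Tannakian categories of perverse sheaves on \emph{commutative} groups appear in \cite{GL,Ka2,KW,FFK}. Our convolution is composition of kernels, which is not commutative, and the main new step is to show that the relevant morphisms nevertheless commute (Lemma \ref{alpha}).

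\subsection{Conventions}
The assumption $\star$ is in force throughout. Let $\kk$ be an algebraic closure of $\F_q$ and $F$ the geometric Frobenius. Put $U=X-S$, an affine curve, and
$$d=(n^2-1)(g-1)+|S|\tbinom n2 .$$
For a class function $f$ on $\mathrm U(N)$, let $\Av(\nu,f)$ be the mean of $f(\Theta_\pi)$ over $\cF_\nu$. Implied constants never depend on $\nu$.

We choose a prime $\ell\nmid q$ and identify $\Qlb$ with $\mathbb C$. Sheaves are mixed $\Qlb$-sheaves defined over $\F_q$, and $\langle k\rangle$ means $[k](k/2)$. A \emph{geometric} morphism is a morphism over $\kk$; these form a Frobenius module $\Hom_\kk$. The trace function of $\cA$ on $\F_Q$-points is $t_\cA$. Points of a stack are weighted by $1/|\Aut|$ in inner products. For a complex $\cA$ of weights $\le0$, we write $\tp\cA$ for the weight $0$ quotient of $\pH^0\cA$. The standard representation of $\SL_n$ is $\St$.

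\section{Parabolic Bundles}\label{s-bundles}

\subsection{Indecomposable bundles}
A \emph{parabolic bundle} is a vector bundle $\cE$ on $X$ with a complete flag in each fibre over $S$. Its endomorphisms are required to preserve the flags. In rank $n$ and a given degree, parabolic bundles form a smooth geometrically irreducible stack of dimension $d+g-1$.

Let $\cM$ be the corresponding stack for $G$. It is smooth of dimension $d$, with geometrically irreducible components $\cM^e$ indexed by $e\in\mathbb Z/n$. As the Brauer group of $X\otimes\F_Q$ vanishes, the points of $\cM(\F_Q)$ are parabolic bundles up to twist by a line bundle. Let $\cR\subset\cM$ be the set of geometrically indecomposable ones.

\begin{lem}\label{indec}
If a parabolic bundle over $\F_Q$ is indecomposable, then its endomorphism ring is the sum of $\F_Q$ and a nilpotent ideal, and it lies in $\cR$. The set $\cR$ is constructible and is contained in an open substack $\Omega$ of finite type.
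\end{lem}

\begin{proof}
The characteristic polynomial of an endomorphism is constant on $X$. Hence the action on the graded pieces of one flag gives a homomorphism $\End\cE\to\F_Q^n$ with nilpotent kernel. Its image is a product of copies of $\F_Q$, and idempotents lift. This proves the first claim. The complement of $\cR$ is the image of the stack of non-trivial idempotents, so it is constructible.

Suppose that the Harder--Narasimhan slopes drop by more than $2g-2+|S|$ at a step $\cE'\subset\cE$. By Serre duality, $\mathcal Hom(\cE/\cE',\cE')(-S)$ has no $H^1$. The local projections onto $\cE'$ that preserve the flags form a torsor under a sheaf containing this one with torsion quotient. So there is a global projection, and $\cE\notin\cR$. The bundles with no such drop form an open substack of finite type.
\end{proof}

\subsection{General bundles}
Let $\cP\subset\Pic X$ be the set of line bundles $\cL$ of degree at most $4$ such that $\cL^n\cong\cO(D)$, for some divisor $D\geq0$ supported on at most $8$ geometric points. It is a proper variety of dimension at most $8$. Let $\mathfrak g_\cE\subset\mathcal End(\cE)/\cO$ be the subsheaf preserving the flags.

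\begin{defn}
Let $\cM^\circ\subset\cM$ be the locus where $H^0(X,\mathfrak g_\cE\otimes\cL)=0$ for all $\cL\in\cP$.
\end{defn}

It is open, by semicontinuity and the properness of $\cP$. On $\cM^\circ$, every flag-preserving map $\cE\to\cE\otimes\cL$ with $\cL\in\cP$ is scalar. Taking $D=0$, we see that the points of $\cM^\circ$ have no non-trivial automorphisms. In particular $\cM^\circ\subset\cR$.

\begin{lem}\label{general}
The substack $\cM^\circ$ meets every component of $\cM$.
\end{lem}

\begin{proof}
We work over $\kk$. Let $\cL_1,\dots,\cL_n$ be line bundles of degree $0$ or $1$. The degree of their sum can be given any value modulo $n$.

Suppose $g\ge19$. Let $Y$ be a reduced divisor of degree $5$, and let $\cE$ be the kernel of a map $\bigoplus\cL_i\to\cO_Y$ which is surjective on each summand. Take a section of $(\mathcal End(\cE)/\cO)\otimes\cL$ with $\cL\in\cP$, and write it generically as a matrix modulo scalars. Its off-diagonal entries are sections of the bundles $\cL_j\cL_i^{-1}\cL(Y)$, of degree at most $10$. The classes $\cL_j\cL_i^{-1}$ for which such a section exists for some $\cL$ form a set of dimension at most $18<g$. So these entries vanish if the $\cL_i$ are general. A diagonal matrix that preserves $\cE$ near $y\in Y$ has regular entries, which all agree at $y$. The differences of the diagonal entries therefore lie in $H^0(\cL(-Y))=0$. Thus $\cE$ lies in $\cM^\circ$, for any flags.

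Suppose $|S|\ge6n+19$, and take $\cE=\bigoplus\cL_i$. Then $(\mathcal End(\cE)/\cO)\otimes\cL$ is a sum of $n^2-1$ line bundles of degree at most $5$. So the pairs formed by $\cL\in\cP$ and a non-zero section up to scalar make up a variety of dimension at most $8+6(n^2-1)-1=6n^2+1$. Such a section vanishes at no more than $5$ points. The flags stable under a non-scalar matrix have codimension at least $n-1$ in the flag variety. Since $(|S|-5)(n-1)>6n^2+1$, a general system of flags is preserved by none of these sections.
\end{proof}

\subsection{Dimension estimation}
The next argument is the one used to show that a stack of bundles is ``very good'' in the sense of Beilinson and Drinfeld.

\begin{lem}\label{nilp}
The stack of pairs $(\cE,\theta)$, where $\cE$ is a parabolic bundle of rank $n$ and $\theta\ne0$ is a nilpotent endomorphism, has dimension at most $d+g-2$.
\end{lem}

\begin{proof}
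The subbundles $\cE_i=\ker\theta^i$ form a filtration whose graded pieces have ranks $k_1,\dots,k_r$, with $r\ge2$. Fix their ranks and degrees, and the position of the filtration relative to the flags. It suffices to bound, at the given point, the dimension of the stack of filtered parabolic bundles of this type with an endomorphism lowering the filtration.

Let $\mathfrak p$ and $\mathfrak n$ be the sheaves of endomorphisms that preserve, respectively lower, the filtration. Deformations are controlled by the hypercohomology of $\mathrm{ad}\,\theta:\mathfrak p\to\mathfrak n$. At the generic point, the centralizer of $\theta$ lies in $\mathfrak p$ and has dimension $\sum k_i^2$, which is the rank of $\mathfrak p/\mathfrak n$. Hence $\mathrm{ad}\,\theta$ is generically surjective, and $h^2=0$. The sheaf $\mathfrak p/\mathfrak n$ is the sum of the sheaves of parabolic endomorphisms of the graded pieces. So the dimension is at most
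$$h^1-h^0=-\chi(X,\mathfrak p/\mathfrak n)=\sum_i\Big(k_i^2(g-1)+|S|\tbinom{k_i}2\Big).$$
This equals $d+g-1-(2g-2+|S|)\sum_{i<j}k_ik_j$.
\end{proof}

\begin{prop}\label{count}
There are $nQ^d(1+O(Q^{-1/2}))$ isomorphism classes in $\cM^\circ(\F_Q)$, and $O(Q^{d-1})$ isomorphism classes in $(\cR-\cM^\circ)(\F_Q)$.
\end{prop}

\begin{proof}
The first claim is the Lang--Weil estimate. For the second, we count the indecomposable parabolic bundles of a fixed degree that lie outside $\cM^\circ$. Those with only scalar endomorphisms have $Q-1$ automorphisms and lie in a substack of dimension at most $d+g-2$. So there are $O(Q^{d+g-1})$ of them. For each of the others, Lemma \ref{indec} shows that $|\Aut\cE|$ is at most $2Q$ times the number of non-zero nilpotent endomorphisms. By Lemma \ref{nilp}, there are again $O(Q^{d+g-1})$ of them.

Finally, $\Pic^0(\F_Q)$ acts by twisting. Its order is asymptotic to $Q^g$, and the stabilizers lie in the $n$-torsion, so have order at most $n^{2g}$.
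\end{proof}

\section{Moments of Low Order}\label{s-low}

\subsection{The space of automorphic functions}
Let $\cV_\nu$ be the space of all functions on $G(E_\nu)\backslash G(\mathbb A_\nu)$ which are invariant under $G(\cO_v)$ for $v\notin S$, and which transform under the Iwahori subgroup $I_s$ by the character defined by the $\chi_{s,i}\circ\Nm$, for $s\in S$. The double cosets for these compact subgroups are the isomorphism classes in $\cM(\F_Q)$.

\begin{lem}\label{space}
The functions in $\cV_\nu$ are supported on $\cR(\F_Q)$ and are cuspidal. The space $\cV_\nu$ is an orthogonal sum of Hecke eigenlines indexed by $\cF_\nu$, and $|\cF_\nu|=nQ^d(1+O(Q^{-1/2}))$.
\end{lem}

\begin{proof}
A double coset supports a non-zero function if and only if our character is trivial on its automorphism group. This holds on $\cM^\circ$. It fails for a decomposable bundle, because scaling one summand acts through a character listed in (b). With Proposition \ref{count}, this gives the support and $\dim\cV_\nu$.

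Let $\phi_P$ be the constant term of $\phi\in\cV_\nu$ along a maximal parabolic subgroup, and let $z=\mathrm{diag}(t,\dots,t,1,\dots,1)$, with $t\in\F_Q^\times$, be central in its Levi factor. By the Iwasawa and Bruhat decompositions, it is enough to evaluate $\phi_P$ at $mk$. Here $m$ lies in the Levi factor, $k_v\in G(\cO_v)$ for all $v$, and $k_s$ is a permutation matrix for $s\in S$. Now
$$\phi_P(mk)=\phi_P(zmk)=\phi_P(mk\cdot k^{-1}zk).$$
The last term is $\phi_P(mk)$ times the value at $\Nm t$ of a character in (b). So $\phi_P=0$.

For an irreducible representation of $G(E_{\nu,s})$, the space of vectors with the given $I_s$-character is the corresponding eigenspace of the Jacquet module. By (a), it is a line for the principal series in the definition of $\cF_\nu$, which are irreducible, and it is zero for all other representations. We conclude by multiplicity one.
\end{proof}

For a place $v\notin S$ and a representation $V$ of $\SL_n$, let $h_{V,v}$ be the spherical function whose Satake transform is the character of $V$. For $x\in U(\F_Q)$, let $T_x$ be the operator $h_{\St,x}$ on $\cV_\nu$. By L.~Lafforgue \cite{LL}, each $\pi\in\cF_\nu$ corresponds to a lisse sheaf $\sigma_\pi$ of rank $n$ on $U\otimes\F_Q$. It is pure of weight $0$, has trivial determinant, and is compatible with $\pi$ at all places. Its Frobenius trace at $x$ is the eigenvalue of $T_x$.

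\begin{lem}\label{spectral}
The class $\Theta_\pi$ of $F^\nu$ on $H^1_c(U_\kk,\sigma_\pi)(1/2)$ is unitary of size $N$, and the other cohomology groups vanish. Its determinant $\delta_\nu$ is independent of $\pi$. If $n=2$, then $\delta_\nu=\prod_s\chi_{s,1}(-1)^\nu$. Moreover, in operator norm,
\begin{equation}\label{bounds}
\Big\|Q^{-1/2}\sum_{x\in U(\F_Q)}T_x\Big\|\le N,\qquad \Big\|Q^{-1}\sum_{x\in U(\F_Q)}T_x^*T_x-1\Big\|=O(Q^{-1/2}).
\end{equation}
\end{lem}

\begin{proof}
The local monodromy of $\sigma_\pi$ at $s$ is the sum of the tame characters attached to the $\chi_{s,i}$. The local characters of a tame sheaf of rank one have trivial product. Applying this to the determinant of a subsheaf, we see from (b) that $\sigma_\pi$ is geometrically irreducible. By (a) it has no inertia invariants. So $H^1_c$ has dimension $N$ and is pure of weight $1$ \cite{De1}. The bounds follow from the trace formula and \cite{De1}, applied to $\sigma_\pi$ and to $\sigma_\pi\otimes\sigma_\pi^\vee$. The latter is tame, so its Betti numbers are bounded.

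The number $\det(-\Theta_\pi)$ is the product of the local root numbers. These equal $1$ outside $S$, as the central character is trivial. At $s$, all the $\mu_i$ have conductor $1$. Unramified twists of the $\mu_i$ with trivial product thus leave $\prod_i\epsilon(1/2,\mu_i,\psi)$ unchanged. For $n=2$ this product is $\mu_1(-1)$, and $N$ is even.
\end{proof}

The inverse characters $\chi_{s,i}^{-1}$ also satisfy $\star$, so the same results hold for them.

\subsection{The contribution of the identity}

\begin{prop}\label{low}
For $k\le4$, the mean $\Av(\nu,|\tr|^{2k})$ tends to $k!$ if $n\ge3$, and to $1\cdot3\cdots(2k-1)$ if $n=2$. If $n=2$, then $\Av(\nu,\tr\Sym^2)$ tends to $1$.
\end{prop}

\begin{proof}
The number $|\tr\Theta_\pi|^{2k}$ is the eigenvalue on $\pi$ of the spherical function
$$h=Q^{-k}\Big(\sum_xh_{\St,x}\Big)^k\Big(\sum_yh_{\St^\vee,y}\Big)^k,\qquad x,y\in U(\F_Q).$$
We compute its trace in the orthonormal basis of $\cV_\nu$ indexed by double cosets. The operator has bounded norm. So by Proposition \ref{count}, the cosets outside $\cM^\circ$ contribute $O(Q^{d-1})$.

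Let $m\in G(\mathbb A_\nu)$ represent a point $\cE$ of $\cM^\circ$. The diagonal entry at $m$ is a sum over the $\gamma\in G(E_\nu)$ with $m^{-1}\gamma m\in\mathrm{supp}(h)\times\prod_sI_s$. A lift of such a $\gamma$ to $\GL_n$ is a flag-preserving map $\cE\to\cE\otimes\cL$, whose determinant has divisor $\sum x_i+(n-1)\sum y_i$. Then $\cL$ has degree $k$ and lies in $\cP$, so $\gamma=1$. The diagonal entry is therefore $h(1)$, and
$$\Av(\nu,|\tr|^{2k})=h(1)+O(Q^{-1/2}).$$

The formula for the inverse Satake transform gives $h_{V,v}(1)=\dim V^{\SL_n}+O(q_v^{-1})$. This value is exactly zero for $V=\St$ or $\St^\vee$. Expand $h(1)$ as a sum over $2k$-tuples of points. A tuple in which some point occurs only once contributes nothing. The remaining tuples in which some point occurs three or more times contribute $O(Q^{-1})$ in all. We are left with the pairings. For $n\ge3$, each $x_i$ must be paired with some $y_j$. For $n=2$, every pairing contributes.

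Finally, let $n=2$. The number $\tr(\Theta_\pi^2)$ is the eigenvalue of
$$-Q^{-1}\Big(\sum_{\deg v=1}(h_{\Sym^2\St,v}-1)+2\sum_{\deg v=2}h_{\St,v}\Big).$$
The same argument applies, with $\deg\cL=1$, and the value of this function at the identity tends to $1$. Now use $2\tr\Sym^2u=(\tr u)^2+\tr(u^2)$, noting that $\tr\Theta_\pi$ is real.
\end{proof}

\section{The Moment Formula}\label{s-moment}

\subsection{Functions of trace type}
The following is the form in which we use the constancy principle of \cite{LMS} and \cite{Sh}.

\begin{lem}\label{const}
Let $M$ and $M'$ be Frobenius modules, pure of weight $0$. If $\Tr(F^\nu,M)-\Tr(F^\nu,M')$ tends to $0$, then $M$ and $M'$ have the same eigenvalues with multiplicities. In particular, if $\Tr(F^\nu,M)$ has a finite limit, then it is constant and equal to $\dim M$.
\end{lem}

\begin{proof}
Suppose that $\sum a_i\alpha_i^\nu\to0$, where the $\alpha_i$ are distinct and of modulus $1$. By Vandermonde, each $a_i\alpha_i^\nu$ is a fixed linear combination of finitely many consecutive terms of this sequence. So $a_i=0$. Apply this to the difference of the two traces, or to a trace minus its limit.
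\end{proof}

\subsection{Kernels}
Let $T$ be the product over $S$ of the diagonal tori of $G$. The $\chi_{s,i}$ define a character $\chi$ of $\Gamma=T(\F_q)$, and the graded pieces of the flags define a $T$-torsor over $\cM$. Let $\cB$ be the quotient of this torsor by $T$ acting through the Lang isogeny. It is a $\Gamma$-gerbe over $\cM$, hence smooth of dimension $d$ with affine diagonal. We write $\cR$ and $\Omega$ also for their preimages in $\cB$.

Every complex on $\cB$ splits according to the characters of $\Gamma$. We label the summands so that the trace function of a complex of type $\chi$ lies in $\cV_\nu$. By Lemma \ref{space}, applied to its cohomology sheaves for all $\nu$, such a complex has zero stalks outside $\cR$. We may thus always compute on $\Omega$, which has finite type.

\begin{defn}
A \emph{kernel} over a variety $Z$ is a mixed constructible complex on $Z\times\cB\times\cB$, bounded above, of type $(\chi,\chi^{-1})$. If no $Z$ is mentioned, it is a point. The convolution of kernels over $Z$ and $Z'$ is the kernel over $Z\times Z'$ given by
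$$\cA*\cA'=p_{13!}(p_{12}^*\cA\otimes p_{23}^*\cA')\langle-d\rangle .$$
\end{defn}

Convolution is associative, and it takes weights $\le w$ and $\le w'$ to weights $\le w+w'$. Its unit $\cI$ is the summand of type $(\chi,\chi^{-1})$ of $\Delta_!\Qlb\langle d\rangle$, where $\Delta$ is the diagonal of $\cB$. A kernel $\cA$ defines the operator $\op(\cA)$ on $\cV_\nu$ with integral kernel $(-Q^{1/2})^dt_\cA$. Convolution corresponds to composition, and
\begin{equation}\label{HS}
\Tr\big(\op(\cA)\op(\cA')^*\big)=Q^d\langle t_\cA,t_{\cA'}\rangle .
\end{equation}

\begin{lem}\label{unit}
The kernel $\cI$ is perverse, of weights $\le0$.
\end{lem}

\begin{proof}
The weight bound is clear, and $\cI\in{}^pD^{\ge0}$ because $\Delta$ is affine. Stratify $\cR\subset\cM$ by substacks $Z$ whose automorphism groups have constant dimension $k$. The inertia stack of $Z$ has dimension $\dim Z+k$. Its weighted number of $\F_Q$-points is the number of isomorphism classes in $Z(\F_Q)$, which is $O(Q^d)$. By Lang--Weil, $\dim Z+k\le d$. The image of $Z$ under the diagonal thus has dimension $\dim Z-k\le d-2k$. Along it, the stalks of $\cI$ lie in degrees $\le2k-d$. Hence $\cI\in{}^pD^{\le0}$.
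\end{proof}

Hecke modifications at points of $U$ do not affect the structure at $S$. For a finite set $I$ and a representation $W$ of $\SL_n^I$, push the Satake sheaf of $W$ forward, with compact supports, from the Hecke stack to $U^I\times\cB\times\cB$. Apply $\langle d\rangle$ and take the summand of type $(\chi,\chi^{-1})$. We obtain a kernel $\cI_W$ over $U^I$. The geometric Satake equivalence with fusion (\cite{MV}; see also \cite[\S1]{VL}) gives the following.

\begin{itemize}
\item[(S1)] $W\mapsto\cI_W$ is a linear functor. It sends the trivial representation to $\Qlb\boxtimes\cI$.
\item[(S2)] We have $\cI_W*\cI_{W'}\cong\cI_{W\boxtimes W'}$. For a map $I\to I'$, pullback along $U^{I'}\to U^I$ corresponds to restriction along $\SL_n^{I'}\to\SL_n^I$. These isomorphisms are functorial, and are compatible with each other and with composition.
\item[(S3)] Let $w\in\mathfrak S_a$, and let $x\in U^a(\kk)$ be fixed by $wF^\nu$. The trace of $wF^\nu$ on $\cI_{\St^{\boxtimes a}}$ over $x$ defines the Hecke operator with eigenvalues $\Tr(wF^\nu,(\sigma_\pi^{\boxtimes a})_x)$.
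\end{itemize}

Here we use the usual modified commutativity constraint, and we choose the sign of the Frobenius structure so that trace functions agree with the classical Satake isomorphism. Then (S3) follows from (S1) and (S2), one closed point at a time.

Let $\rho$ denote the projection that forgets the factor $U$, and put
$$\cH=\cI_\St\langle1\rangle,\qquad\cJ=\rho_!\cH .$$

\subsection{Exactness}

\begin{prop}\label{exact}
Let $\cA$ range over the perverse kernels.
\begin{itemize}
\item[(i)] The functors $\cA\mapsto\cH*\cA$ and $\cA\mapsto\cA*\cH$ are exact functors to perverse sheaves. They preserve purity and weights.
\item[(ii)] They are fully faithful for geometric morphisms between pure objects of weight $0$.
\item[(iii)] The functors $\cA\mapsto\cJ*\cA$ and $\cA\mapsto\cA*\cJ$ are exact functors to perverse sheaves.
\end{itemize}
\end{prop}

\begin{proof}
We treat convolution on the left. The other side is the same, with $\chi^{-1}$ and the adjoint operators. A perverse kernel has a finite filtration with pure quotients, so we may assume that $\cA$ is pure of weight $0$.

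(i) Since $\St$ is minuscule, the Hecke stack is a $\mathbb P^{n-1}$-bundle over $U\times\cB$ in both ways. So $\cH*\cA$ is pure of weight $0$, and the functor commutes with Verdier duality. Its trace function over $x$ is $-Q^{-1/2}T_xt_\cA$, where $T_x$ acts on the first variable. By \eqref{bounds} and Lemma \ref{inner}, its norm is bounded. Lemma \ref{criterion} gives $\pH^j(\cH*\cA)=0$ for $j>0$. The same applies to the dual of $\cA$, so $\cH*\cA$ is perverse.

(ii) By \eqref{bounds},
$$\langle t_{\cH*\cA},t_{\cH*\cA'}\rangle=\langle t_\cA,t_{\cA'}\rangle+O(Q^{-1/2}).$$
Lemmas \ref{inner} and \ref{const} then show that $\Hom_\kk(\cA,\cA')$ and $\Hom_\kk(\cH*\cA,\cH*\cA')$ have the same dimension. In particular, no non-zero pure object is killed. The geometric simple summands of $\cA$ that are killed would span a Frobenius-stable subobject, so there are none. By geometric semisimplicity, the functor is faithful. Hence it is also full.

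(iii) We have $\cJ*\cA=\rho_!(\cH*\cA)$, and $U$ is an affine curve. So this complex lies in perverse degrees $0$ and $1$. Moreover $\rho^*\pH^1(\cJ*\cA)[1](1)$ is a quotient of $\cH*\cA$ \cite[4.2.6]{BBD}, so $\pH^1$ is pure of weight $1$. The trace function is $-Q^{-1/2}\sum_xT_xt_\cA$, whose norm is bounded by \eqref{bounds}. By Lemma \ref{criterion}, $\pH^1=0$.
\end{proof}

\subsection{Moments are multiplicities}

\begin{defn}
For $a\ge0$, let $\cJ_a=\cJ^{*a}$, with $\cJ_0=\cI$, and let $\cK_a=\tp\cJ_a$.
\end{defn}

By Lemma \ref{unit} and Proposition \ref{exact}, $\cJ_a$ is perverse of weights $\le0$. By (S2), the group $\mathfrak S_a$ acts on $\cH^{*a}$, with the Koszul rule for the shifts. Hence it acts on $\cJ_a$ and $\cK_a$. For an idempotent $e\in\mathbb Q[\mathfrak S_a]$ and $u\in\mathrm U(N)$, put $f_e(u)=\tr(e\,u^{\otimes a})$. The Schur characters are functions of this form, and so are the powers of $\tr$.

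\begin{thm}\label{moment}
For idempotents $e\in\mathbb Q[\mathfrak S_a]$ and $e'\in\mathbb Q[\mathfrak S_b]$, we have
$$n\cdot\Av(\nu,f_e\overline{f_{e'}})=\Tr\big(F^\nu,\Hom_\kk(e\cK_a,e'\cK_b)^\vee\big)+O(Q^{-1/2}).$$
\end{thm}

\begin{proof}
We have $R\Gamma_c(U_\kk,\sigma_\pi)\langle1\rangle=H^1_c(U_\kk,\sigma_\pi)(1/2)$, placed in degree $0$. So (S3), the trace formula on $U^a$ and the K\"unneth formula show that $\op(e\cJ_a)$ has eigenvalue $f_e(\Theta_\pi)$ on $\pi$. Now combine \eqref{HS}, Lemma \ref{inner} and the estimate for $|\cF_\nu|$ in Lemma \ref{space}.
\end{proof}

\section{The Monodromy Group}\label{s-group}

Write $\rH(a,b)=\Hom_\kk(\cK_a,\cK_b)$. Associativity constraints are omitted from the notation. By Lemma \ref{geom}, we may apply $\tp$ to the convolution of a geometric morphism with a kernel of weights $\leq0$.

\subsection{Tensor products of morphisms}
By Proposition \ref{exact}(iii), the map $\cJ_c*\cJ_a\to\cJ_c*\cK_a$ is surjective, and its kernel has weights $<0$. Hence $\tp(\cJ_c*\cK_a)=\cK_{c+a}$, and likewise on the other side. For $f\in\rH(a,b)$, define
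$$1_c\otimes f=\tp(\cJ_c*f),\qquad f\otimes1_c=\tp(f*\cJ_c).$$
These operations are linear, commute with $F$, respect composition, and take permutations to the expected permutations. They are associative: for instance, both bracketings of $1_c\otimes f\otimes1_{c'}$ are induced by $\cJ_c*f*\cJ_{c'}$.

\begin{lem}\label{interchange}
For $f\in\rH(a,b)$ and $f'\in\rH(a',b')$, we have
$$(f\otimes1_{b'})(1_a\otimes f')=(1_b\otimes f')(f\otimes1_{a'}).$$
\end{lem}

\begin{proof}
Consider the natural map
$$\kappa:\cK_{b+b'}=\tp(\cJ_b*\cK_{b'})\longrightarrow\tp(\cK_b*\cK_{b'}).$$
The kernel $\mathcal N$ of $\cJ_b\to\cK_b$ has weights $\le-1$. Hence so does $\pH^0(\mathcal N*\cK_{b'})$, and $\kappa$ is injective by the long exact sequence. Since $\kappa$ is induced by $\cJ_b*\cJ_{b'}\to\cK_b*\cK_{b'}$, it also factors through $\tp(\cK_b*\cJ_{b'})$. Such maps exist for all pairs of indices, and they intertwine $1\otimes f'$ with $\tp(1*f')$, and $f\otimes1$ with $\tp(f*1)$. So both sides of the identity, followed by $\kappa$, equal $\tp(f*f')\circ\kappa$.
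\end{proof}

The spaces $\rH(a,b)$ therefore form a monoidal category.

\subsection{Commutativity}
Let $\beta_{a,b}\in\mathfrak S_{a+b}$ be the permutation exchanging a block of $a$ letters with a block of $b$ letters. It need not commute with arbitrary morphisms. We now measure the failure.

Push the permutation $\beta_{1,a}$ of $\cH^{*(1+a)}$ forward along the $a$ coordinates of the second block. This gives an isomorphism over $\F_q$,
$$c_a:\cH*\cJ_a\longrightarrow\cJ_a*\cH .$$
It commutes with $\mathfrak S_a$, and it satisfies $\rho_!c_a=\beta_{1,a}$ and $c_{a+b}=(1*c_b)(c_a*1)$. By Proposition \ref{exact}(i), it induces an isomorphism $\bar c_a:\cH*\cK_a\to\cK_a*\cH$. By Proposition \ref{exact}(ii), for each $f\in\rH(a,b)$ there is a unique $\alpha f\in\rH(a,b)$ with
\begin{equation}\label{defalpha}
\bar c_b\circ(\cH*\alpha f)=(f*\cH)\circ\bar c_a .
\end{equation}
The map $\alpha$ is linear, commutes with $F$, respects composition and fixes permutations.

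We also have a decomposition $\rH(a,b)=\bigoplus_{i\in\mathbb Z/n}\rH_i(a,b)$, according to the connected component of the second factor $\cB$.

\begin{lem}\label{alpha}
Let $f\in\rH(a,b)$.
\begin{itemize}
\item[(i)] $\beta_{1,b}\circ(1_1\otimes\alpha f)=(f\otimes1_1)\circ\beta_{1,a}$.
\item[(ii)] $\alpha(1_1\otimes f)=1_1\otimes\alpha f$ and $\alpha(f\otimes1_1)=\alpha f\otimes1_1$.
\item[(iii)] $\alpha^nf=f$, and $\alpha$ permutes the spaces $\rH_i(a,b)$ in one cycle.
\end{itemize}
\end{lem}

\begin{proof}
(i) Apply $\tp\circ\rho_!$ to \eqref{defalpha}.

(ii) The isomorphisms
$$(1*\bar c_a)(c_1*1):\cH*\cJ*\cK_a\longrightarrow\cJ*\cK_a*\cH$$
intertwine $\cH*\cJ*\alpha f$ with $\cJ*f*\cH$. They are induced by $c_{1+a}$, so they induce $\bar c_{1+a}$ on the quotients $\cH*\cK_{1+a}$ and $\cK_{1+a}*\cH$. This proves the first identity. For the second, use $(1*c_1)(\bar c_a*1)$.

(iii) Moving $n$ copies of $\cH$ past $\cK_a$, one at a time, gives isomorphisms over $U^n$,
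$$\gamma_a:\cH^{*n}*\cK_a\longrightarrow\cK_a*\cH^{*n}.$$
By \eqref{defalpha}, they intertwine $\cH^{*n}*\alpha^nf$ with $f*\cH^{*n}$. They are compatible, under $\cJ_a\to\cK_a$, with the commutation isomorphisms $\cH^{*n}*\cJ_a\to\cJ_a*\cH^{*n}$ given by (S2).

Restrict to the diagonal $U\subset U^n$. There $\cH^{*n}$ becomes $\cI_{\St^{\otimes n}}\langle n\rangle$. The trivial representation of $\SL_n$ is the summand $\Lambda^n\St$ of $\St^{\otimes n}$. Composing with its inclusion and its projection, we obtain from $\gamma_a$ an endomorphism $\gamma_a'$ of $\Qlb\langle n\rangle\boxtimes\cK_a$, and
$$\gamma_b'\circ(1\boxtimes\alpha^nf)=(1\boxtimes f)\circ\gamma_a' .$$
The isomorphisms in (S2) are functorial in the representation, so the corresponding endomorphism of $\Qlb\langle n\rangle\boxtimes\cJ_a$ is the identity. Up to a shift, $\Qlb\langle n\rangle\boxtimes\cK_a$ is a perverse quotient of this sheaf. Hence $\gamma'_a$ is the identity, and $\alpha^nf=f$.

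Finally, $\cH$ is supported on pairs of bundles whose degrees differ by $1$ modulo $n$. Convolution with $\cH$ on the right thus shifts the component of the second variable by a fixed $\epsilon=\pm1$, while convolution on the left preserves it. So $\alpha\rH_i\subset\rH_{i+\epsilon}$.
\end{proof}

\begin{defn}
Let $\cC$ be obtained from the category with objects $a\ge0$ and morphisms $\rH(a,b)^\alpha$, by adjoining direct sums and images of idempotents. We write $\mathbf 1$ and $A$ for the objects $0$ and $1$.
\end{defn}

By Lemma \ref{alpha}(ii), $\cC$ is monoidal. By (i), the permutations $\beta_{a,b}$ are natural, so $\cC$ is symmetric monoidal. By (iii), the projection $\rH(a,b)^\alpha\to\rH_0(a,b)$ is bijective. So, as a linear category, $\cC$ is equivalent to a full subcategory of the semisimple perverse sheaves over $\kk$, closed under sums and summands. Thus $\cC$ is semisimple abelian.

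As a Frobenius module, $\rH(a,b)$ is a sum of $n$ copies of $\rH(a,b)^\alpha$. Theorem \ref{moment} becomes
\begin{equation}\label{final}
\Av(\nu,f_e\overline{f_{e'}})=\Tr\big(F^\nu,\Hom_\cC(eA^{\otimes a},e'A^{\otimes b})^\vee\big)+O(Q^{-1/2}).
\end{equation}

\subsection{The group}

\begin{thm}\label{tannaka}
There is a reductive subgroup $H\subset\SL_N$ and a tensor equivalence $\cC\simeq\mathrm{Rep}(H)$ which takes $A$ to the standard representation.
\end{thm}

\begin{proof}
Apply \eqref{final} and Lemma \ref{const} to three pairs of functions.
\begin{itemize}
\item The pair $(1,1)$ gives $\End(\mathbf 1)=\Qlb$.
\item The character of $\Lambda^{N+1}$ vanishes on $\mathrm U(N)$, so $\Lambda^{N+1}A=0$.
\item Since $|\det|=1$, the space $\End(\Lambda^NA)$ is a line.
\end{itemize}
Furthermore $\Av(\nu,\det)=\delta_\nu$ does not tend to $0$, so $\Hom(\Lambda^NA,\mathbf 1)\neq0$. Hence $\Lambda^NA\cong\mathbf 1$.

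These properties imply that $A$ has a dual, by an argument going back to Doplicher and Roberts. Let $P_k$ denote the antisymmetrizer. Choose $\varepsilon:A^{\otimes N}\to\mathbf 1$ and $\eta:\mathbf 1\to A^{\otimes N}$ with $\varepsilon\eta=1$ and $\eta\varepsilon=P_N$. With $\tau=(12)$, we have
$$0=(N+1)P_{N+1}=(1\otimes P_N)-N(1\otimes P_N)\tau(1\otimes P_N).$$
So $(1\otimes\varepsilon)\tau(1\otimes\eta)=1/N$. By naturality, $1\otimes\varepsilon=(\varepsilon\otimes1)\beta_{1,N}$. The permutation $\beta_{1,N}\tau$ is a cycle on the last $N$ letters. Therefore
$$(\varepsilon\otimes1_A)(1_A\otimes\eta)=(-1)^{N-1}/N .$$
After rescaling, this is one of the two identities for a duality between $A$ and $A^{\otimes(N-1)}$. The composite in the other identity is then an idempotent, whose image is dual to $A$. So $\cC$ is rigid.

The objects killed by some exterior power are stable under sums, tensor products and summands. So every object of $\cC$ has this property. By Deligne's criterion \cite[Th\'eor\`eme 7.1]{De2}, $\cC$ is Tannakian. It is neutral, because it is generated by one object over an algebraically closed field. The object $A$ is a faithful representation of dimension $N$ with trivial determinant, and the group is reductive because $\cC$ is semisimple.
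\end{proof}

We use the following case of a theorem of Guralnick and Tiep \cite[Theorem 1.4]{GT}. Let $V$ have dimension $N\ge7$, let $\mathbf G$ be $\GL(V)$ or $\mathrm O(V)$, and let $H\subset\mathbf G$ be a closed subgroup with reductive identity component. If $\End_H(V^{\otimes4})$ and $\End_{\mathbf G}(V^{\otimes4})$ have the same dimension, then $H$ contains $[\mathbf G,\mathbf G]$. The latter dimension is $24$ for $\GL(V)$ and $105$ for $\mathrm O(V)$.

\begin{thm}\label{big}
We have $H=\SL_N$ if $n\ge3$, and $H=\SO_N$ if $n=2$.
\end{thm}

\begin{proof}
By \eqref{final} and Lemma \ref{const}, the limits in Proposition \ref{low} are exact dimensions. Thus $A$ is irreducible, and $\dim\End_H(A^{\otimes4})$ is $24$ if $n\geq3$ and $105$ if $n=2$. If $n=2$, then $\Hom_H(\Sym^2A,\mathbf 1)$ is a line. A generator is non-degenerate because $A$ is irreducible, so $H\subset\mathrm O(A)$. As $N\ge7$ and $H\subset\SL_N$, the theorem of Guralnick and Tiep gives the result.
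\end{proof}

\section{Equidistribution and Examples}\label{s-proof}

\subsection{Proof of Theorem \ref{main}}
By the Peter--Weyl theorem, it suffices to treat the irreducible characters of $\mathrm U(N)$. Each is a Schur character $s_\lambda$ times a power of $\det$, and $\det$ equals $\delta_\nu$ both on $\cG_\nu$ and on the $\Theta_\pi$. So we may take $f=s_\lambda$. By \eqref{final},
$$\Av(\nu,s_\lambda)=\Tr\big(F^\nu,\Hom_H(S^\lambda A,\mathbf 1)^\vee\big)+O(Q^{-1/2}).$$

Let $n\geq3$. If $s_\lambda$ is a power of $\det$, there is nothing to prove. Otherwise $\Hom_H(S^\lambda A,\mathbf 1)=0$ by Theorem \ref{big}, and the integral of $s_\lambda$ over $\cG_\nu$ also vanishes.

Let $n=2$. By the first fundamental theorem of invariant theory for $\SO_N$, the space $\Hom_H(A^{\otimes a},\mathbf 1)$ is spanned by permuted tensor products of the quadratic form and the determinant. Frobenius respects tensor products and permutations. By Lemma \ref{const}, it fixes the form, since $\Av(\nu,\tr\Sym^2)\to1$. By the same lemma it multiplies the determinant by $\delta_1$, since $\Av(\nu,\det)=\delta_1^\nu$. Thus $F$ acts on all these invariants in the same way as an element $u_0\in\mathrm O(N)$ of determinant $\delta_1$. The trace above is therefore the trace of $u_0^\nu$ on the $\SO_N$-invariants of $S^\lambda$. This is the integral of $s_\lambda$ over $u_0^\nu\SO(N)=\cG_\nu$. \qed

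\subsection{Central values}

\begin{proof}[Proof of Corollary \ref{central}]
The order of $L(z,\pi)$ at $1/2$ is the multiplicity of the eigenvalue $1$ in $\Theta_\pi$. Let $r\in\{0,1\}$ be the order predicted by the corollary. The multiplicity is at least $r$, by the functional equation. The set $Z_r\subset\mathrm U(N)$ where it exceeds $r$ is closed, and has measure zero in $\cG_\nu$.

Choose continuous class functions that decrease to the indicator function of $Z_r$. Their integrals over $\cG_\nu$ tend to zero uniformly in $\nu$. This is clear for $n=2$, where only two cosets occur. For $n\geq3$ it follows from Dini's theorem on the circle of determinants. Now apply Theorem \ref{main}.
\end{proof}

Theorem \ref{main} also gives all the moments of the central values, in the form predicted by random matrix theory.

\begin{cor}
For all integers $j,k\ge0$,
$$\frac1{|\cF_\nu|}\sum_{\pi\in\cF_\nu}L(\tfrac12,\pi)^j\,\overline{L(\tfrac12,\pi)}^{\,k}=\int_{\cG_\nu}\det(1-u)^j\,\overline{\det(1-u)}^{\,k}\,du+O(q^{-\nu/2}).$$
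\end{cor}

\begin{proof}
The integrand is a finite linear combination of characters of $\mathrm U(N)$.
\end{proof}

\subsection{Examples}\label{examples}
\begin{itemize}
\item[(i)] Let $n=2$, $g\ge19$ and $S=\{s\}$. Any pair $(\xi,\xi^{-1})$ with $\xi^2\ne1$ satisfies $\star$. The zeros follow the law of the component of $\mathrm O(4g-2)$ with determinant $\xi(-1)^\nu$. If $\xi(-1)=1$, the proportion of $\pi\in\cF_\nu$ with $L(1/2,\pi)\ne0$ tends to $1$.
\item[(ii)] For any $n$, let $\xi$ be a character of $\F_q^\times$ of order greater than $2^n$. The characters $\xi,\xi^2,\dots,\xi^{2^{n-2}},\xi^{1-2^{n-1}}$ are distinct and have trivial product, and no proper non-empty subfamily has trivial product. They satisfy $\star$ when $S=\{s\}$ and $g\ge19$.
\item[(iii)] Let $\xi$ and $\xi'$ have coprime orders, both greater than $2^n$. Use the construction in (ii) with $\xi$ at one point of $S$, and with $\xi'$ at the others. Then $\star$ holds in any genus as soon as $|S|\ge6n+19$. This includes $X=\mathbb P^1$.
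\end{itemize}

\appendix
\section{Weights and Inner Products}

After adding a level structure along a large divisor, the stack $\Omega$ becomes the quotient of a variety by a connected affine group. In this appendix, all stacks are quotients of this kind.

We use the following facts from \cite[\S5]{BBD}, which carry over to such stacks \cite{Su1,Su2}. A mixed perverse sheaf has a weight filtration, whose graded pieces are exact functors and are geometrically semisimple. If a complex has weights $\le w$, then its $\pH^j$ has weights $\le w+j$. The functors $f^*$, $f_!$ and $\otimes$ respect upper bounds on weights. If $\cA$ and $\cA'$ are perverse and pure of weight $0$, then $\Hom_\kk(\cA,\cA')$ is pure of weight $0$.

\begin{lem}\label{inner}
If $\cA$ and $\cA'$ are perverse of weights $\le0$, then
$$\langle t_\cA,t_{\cA'}\rangle=\Tr\big(F^\nu,\Hom_\kk(\tp\cA,\tp\cA')^\vee\big)+O(Q^{-1/2}).$$
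\end{lem}

\begin{proof}
Pull back along a torsor under a connected affine group of dimension $r$, and apply $\langle r\rangle$. This preserves $\Hom_\kk$, and it multiplies the inner product by $1+O(Q^{-1})$. So we may work on a variety.

Suppose that $\cA$ and $\cA'$ are pure of weight $0$. Then $\overline{t_{\cA'}}=t_{\mathbb D\cA'}$ \cite[\S1.8]{Ka1}. The group $H^i_c(\cA\otimes\mathbb D\cA')$ has weights $\le i$, and is dual to $\mathrm{Ext}_\kk^{-i}(\cA,\cA')$, which vanishes for $i>0$. The trace formula gives the claim. In particular, a pure perverse sheaf of weight $w$ has a trace function of norm $O(Q^{w/2})$. The general case now follows from the weight filtration.
\end{proof}

\begin{lem}\label{criterion}
Let $\cA$ be a bounded complex of weights $\le0$, such that $\pH^j\cA$ is pure of weight $j$ for every $j>0$. If $\|t_\cA\|$ is bounded in $\nu$, then $\pH^j\cA=0$ for $j>0$.
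\end{lem}

\begin{proof}
Suppose that $j>0$ is maximal with $\pH^j\cA\neq0$, and put $\cA'=\pH^j\cA(j/2)$. By Lemma \ref{inner},
$$Q^{-j}\|t_\cA\|^2=\Tr\big(F^\nu,\Hom_\kk(\cA',\cA')^\vee\big)+O(Q^{-1/2}).$$
The left side tends to $0$. By Lemma \ref{const} we get $\cA'=0$, a contradiction.
\end{proof}

\begin{lem}\label{geom}
Let $\Phi$ be a composite of convolutions with kernels of weights $\le0$, and let $\cA$ and $\cA'$ be perverse kernels, pure of weight $0$. For every geometric morphism $f:\cA\to\cA'$, the map $\pH^0\Phi(f)$ respects the weight filtrations. It therefore induces a map $\tp\Phi(f)$, which depends on $f$ in a Frobenius-equivariant way.
\end{lem}

\begin{proof}
Let $M=\Hom_\kk(\cA,\cA')$. The evaluation map $M\otimes\cA\to\cA'$ is defined over $\F_q$. So the induced map $M\otimes\pH^0\Phi(\cA)\to\pH^0\Phi(\cA')$ respects weights. Since $M$ is pure of weight $0$, the claim follows.
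\end{proof}

\end{document}
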